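# Classification of links up to $h$-solvability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martin proved that two links with vanishing linking numbers are 0-solve equivalent exactly when they are band-pass equivalent, and she classified such links by Arf and Milnor invariants. We extend the geometric classification to all links and to every level $h$ of the solvable filtration. We show that $h$-solve equivalence is generated by concordance and one local move, and that it coincides with Whitney tower concordance of height $h+2$. In particular, a link is $h$-solvable if and only if it bounds a Whitney tower of height $h+2$ in the 4-ball. We also extend the algebraic classification to all links at level 0 and to knots at level 1: every algebraically slice knot is 1-solvable.

## 1. Introduction

Link concordance is one of the most concrete settings in which to study smooth 4-manifolds. Concordance classes of $m$-component string links form a group $\mathcal C^m$, which for $m=1$ is the knot concordance group. Cochran, Orr and Teichner [COT] filtered this group by the subgroups $\mathcal F^m_h$ of $h$-solvable links, for $h=0,0.5,1,\dots$. Solvability is defined by the existence of a 4-manifold. One would like to recognize it from the link itself, either geometrically or through invariants.

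Martin [Mar] did both at level 0. For links with vanishing linking numbers, she showed that 0-solve equivalence is band-pass equivalence, and that it is detected by the Arf invariants of the components, $\bar\mu(ijk)$, and $\bar\mu(iijj)$ modulo 2. Meilhan and Yasuhara [MY] later classified all links up to band-pass moves.

Less is known above level 0. For links there are obstructions to 0.5-solvability [MO, CNT] and a recent theory of algebraic concordance [CCS]. A knot is 0.5-solvable exactly when it is algebraically slice [COT]. Davis, Martin, Otto and Park [DMOP] proved that algebraically slice knots of genus one are 1-solvable. At every level, a link bounding a Whitney tower of height $h+2$ is $h$-solvable [COT, Theorem 8.12]; see [Cha, Dav] for relative versions. To our knowledge, the converse was known only for $h=0$ [Mar] and for knots at $h=0.5$ [COT].

Our main theorem gives a geometric classification at every level. An *$h$-move* is a band sum with a specific iterated Bing double of the Hopf link (Definition 2.3).

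**Theorem 4.1.** *Let $h\ge0$ be an integer or half-integer. For ordered, oriented $m$-component links $L$ and $L'$, with arbitrary linking numbers, the following conditions are equivalent:*

1. *$L$ and $L'$ are $h$-solve equivalent;*
2. *$L$ and $L'$ are related by a finite sequence of concordances and $h$-moves;*
3. *$L$ and $L'$ are Whitney tower concordant of height $h+2$.*

**Corollary 4.2.** *A link is $h$-solvable if and only if it bounds a Whitney tower of height $h+2$ in $B^4$.*

Gropes cannot replace Whitney towers in this statement, by work of Otto [Ott].

At $h=0$, condition (2) is band-pass equivalence. Together with [MY], this gives Martin's theorem without her hypothesis on linking numbers (Corollary 6.1). For knots, we carry the algebraic classification up to level 1.

**Theorem 5.1.** *A knot is 1-solvable if and only if it is algebraically slice. Thus $\mathcal F^1_{0.5}=\mathcal F^1_1$.*

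This settles the question studied in [DMOP]. Otto [Ott] showed that the analogous equality fails for links with sufficiently many components. We show that it fails for every $m\ge2$ (Proposition 6.3).

We do not obtain complete algebraic invariants for links with $m\geq2$ at levels $h\ge0.5$. We also leave open whether $\mathcal F^1_{n.5}=\mathcal F^1_{n+1}$ for $n\ge1$.

## 2. Preliminaries

Everything is smooth and oriented, and links are ordered. We write $U$ for the unlink, $M_L$ for the 0-surgery on $L$, and $I=[0,1]$. Throughout,
$$n=\lfloor h\rfloor,\qquad p=\lceil h\rceil .$$
A loop or connected surface in a space $W$ has *depth $d$* if its fundamental group maps into the derived subgroup $\pi_1(W)^{(d)}$.

**Definition 2.1.** An *$h$-system* in a 4-manifold is a family of closed, connected, embedded surfaces $X_1,Y_1,\dots,X_k,Y_k$ with trivial normal bundles. They are disjoint, except that $X_i$ meets $Y_i$ in one positive transverse point. Each $X_i$ has depth $p$ and each $Y_i$ has depth $n$.

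A link $L$ is *$h$-solvable* if $M_L$ bounds a compact 4-manifold $W$ such that $\mathbb Z^m\cong H_1(M_L)\to H_1(W)$ is an isomorphism and some $h$-system represents a basis of $H_2(W)$.

**Definition 2.2.** A *Whitney tower of height $j$* consists of layers $\mathcal W_1,\dots,\mathcal W_j$. The first layer is a properly immersed surface. For $i>1$, the layer $\mathcal W_i$ consists of framed Whitney disks pairing all double points of $\mathcal W_{i-1}$, with interiors disjoint from all lower layers. A tower of *height $j.5$* has a further layer $\mathcal W_{j+1}$ pairing the double points of $\mathcal W_j$. Its interior may meet $\mathcal W_j$, but no lower layer.

A link *bounds* a tower if $\mathcal W_1$ consists of disks in $B^4$ bounded by its components. Two links are *Whitney tower concordant* if $\mathcal W_1$ consists of annuli in $S^3\times I$ joining corresponding components.

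**Definition 2.3.** An *$h$-model* is obtained from the Hopf link by replacing one component with its $(p+1)$-fold iterated untwisted Bing double, and the other with its $(n+1)$-fold one. Any orientation is allowed, and the mirror image of a model is a model. An *$h$-move* adds a split copy of an $h$-model to a link and joins each new component to the original link by one band. We also allow the inverse operation.

A *band-pass move* passes one band through another, where each band consists of two oppositely oriented strands of a single component.

We use two standard operations on an immersed connected surface $G$ in a 4-manifold. Let $\Theta$ be a closed, connected, embedded surface with trivial normal bundle.

- **(T1)** If $\Theta$ is disjoint from $G$, tubing them together adds $\pm[\Theta]$ to the class of $G$.
- **(T2)** Suppose $\Theta$ meets $G$ transversely in one point. We can remove a double point of $G$ by tubing one sheet into a parallel copy of $\Theta$. We can also add $\pm[\Theta]$ to the class of $G$ by resolving its intersection with a parallel copy of $\pm\Theta$. The result still meets $\Theta$ once.

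Neither operation creates double points. The new surface is abstractly $G\#\Theta$, so it has depth $d$ if both $G$ and $\Theta$ do.

## 3. $h$-Solve Equivalence

**Definition 3.1.** Links $L$ and $L'$ are *$h$-solve equivalent*, written $L\sim_hL'$, if there are:

1. a compact connected cobordism $Z$ from $S^3$ to $S^3$ with $H_1(Z)=0$;
2. a union $C\subset Z$ of disjoint embedded annuli joining corresponding components of $L$ and $L'$;
3. an $h$-system in $Z\setminus C$ representing a basis of $H_2(Z)$.

This is the usual relative form of solvability; compare [Cha, Dav]. Martin's definition uses 0-surgeries and requires vanishing linking numbers. Where hers applies, the two agree by her theorem and Corollary 6.1.

**Proposition 3.2.** *The relation $\sim_h$ is an equivalence relation and is implied by concordance. A link $L$ is $h$-solvable if and only if $L\sim_hU$.*

*Proof.* A concordance satisfies Definition 3.1 with the empty system. Reversing the orientations of $Z$ and of the $Y_i$ proves symmetry. Gluing proves transitivity.

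Let $W$ be as in Definition 2.1, and attach 0-framed 2-handles along the meridians of $L$. The result has boundary $S^3$, trivial $H_1$, and the same $H_2$ as $W$. The cocores are disks bounded by $L$, with exterior $W$. Removing a ball that meets each disk in a standard subdisk gives $L\sim_hU$.

Conversely, cap off $U$ with standard disks in $B^4$. The resulting disks for $L$ miss a basis of second homology. Their exterior therefore has boundary $M_L$, has first homology free on the meridians, and has the given system as a basis of $H_2$. ∎

We now introduce the manifolds in which the main argument takes place. Fix a 4-ball $B$ in the interior of $S^3\times I$. For a link $P\subset\partial B$, let
$$Q_P=\big((S^3\times I)\setminus\operatorname{int}B\big)\cup(\text{0-framed 2-handles along }P).$$
Its boundary consists of $S^3\times\{0,1\}$ and $M_P$. Let $D_j$ be the cocore of the handle attached along $P_j$, and let $\mu_j=\partial D_j$, a meridian of $P_j$. Both $Q_P$ and $Q_P\setminus D_j$ are simply connected. The group $H_2(Q_P)$ has a basis dual to the cocores.

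To *double* a component is to replace it by $g\ge1$ untwisted parallel copies and then Bing double each copy. The next lemma is the model decomposition of a 2-handle due to Freedman and Lin [FL]; see also [Kru].

**Lemma 3.3.** *Let $G$ be obtained from $D_j$ by adding $g\ge1$ trivial handles. The exterior of $G$ in $Q_P$ is $Q_{P'}$, where $P'$ is obtained by doubling $P_j$ with $g$ copies. This identification is the identity away from the $j$th handle. The meridians of the new components are push-offs of a symplectic basis of $G$, and the meridian of $G$ is the longitude of $P_j$.*

If $P^0$ is a split union of $k$ Hopf links, then $M_{P^0}=S^3$ and
$$Q_{P^0}\cup B^4=(S^3\times I)\#k(S^2\times S^2).$$
The cocores close up in $B^4$ to the standard spheres.

**Proposition 3.4.** *If $L\sim_hL'$, we may choose $Z=Q_{P^0}\cup B^4$ and $C\subset Q_{P^0}$ with the following property. The $h$-system meets $Q_{P^0}$ in disjoint connected surfaces $G_j$, one for each component of $P^0$, such that $\partial G_j=\mu_j$ and $G_j-D_j$ is null-homologous.*

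*Proof.* We first make $Z$ simply connected. Let $Z^\circ$ be the complement of $C$ and the system. The group $\pi_1(Z)$ is perfect and is a quotient of $\pi_1(Z^\circ)$. So any of its elements is represented by an embedded loop $\gamma$ of depth $p+1$ in $Z^\circ$. This loop bounds an immersed surface of depth $p$ in $Z^\circ$.

Since $H_1(Z)=0$ and the intersection form is even, $Z$ is spin. Perform spin surgery on $\gamma$. The surface closes up to a surface $X$ meeting the belt sphere $Y$ once, and these two classes extend the given basis of $H_2$. The number $X\cdot X$ is even, so (T2) lets us make $X$ embedded with $X\cdot X=0$. Add $X,Y$ to the system. Finitely many such surgeries kill $\pi_1(Z)$.

Cap off $Z$ with two balls. We use two theorems of Wall [W1, W2]. Closed simply connected 4-manifolds with isomorphic intersection forms become diffeomorphic after adding copies of $S^2\times S^2$. Also, every isometry of the form of $\#k(S^2\times S^2)$ is realized by a diffeomorphism. So, after adding copies of $S^2\times S^2$ and putting their spheres in the system, there is a diffeomorphism to $\#k(S^2\times S^2)$ taking the classes of the system to the standard basis.

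Join small balls around the points $X_i\cap Y_i$ by tubes that miss all the surfaces. This gives a ball disjoint from $C$ whose boundary meets the system in a split union of Hopf links. By the disk theorem, we may isotope the diffeomorphism to carry this ball and the two caps to the standard ones by prescribed orientation-preserving maps. Choose the map on the first ball to match the Hopf links with the $\mu_j$. ∎

## 4. Classification of Links up to $h$-Solve Equivalence

**Theorem 4.1.** *For $m$-component links $L$ and $L'$, the following conditions are equivalent:*

1. *$L\sim_hL'$;*
2. *$L$ and $L'$ are related by concordances and $h$-moves;*
3. *$L$ and $L'$ are Whitney tower concordant of height $h+2$.*

Taking $L'=U$ and applying Proposition 3.2 gives the following.

**Corollary 4.2.** *A link is $h$-solvable if and only if it bounds a Whitney tower of height $h+2$ in $B^4$.*

We prove the theorem by a sequence of lemmas, in the order (2)⇒(1), (3)⇒(2), (1)⇒(3). The last implication is the main one.

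**Lemma 4.3.** *If $L'$ is obtained from $L$ by an $h$-move, then $L\sim_hL'$.*

*Proof.* Let $H$ be the model used in the move. Start with one Hopf link and apply Lemma 3.3 repeatedly with $g=1$. This exhibits $Q_H$ as the exterior of a ball and a family of punctured tori in $Z=(S^3\times I)\#(S^2\times S^2)$. The first two punctured tori close up in the ball to tori $X,Y$. These meet once, have trivial normal bundles, and form a basis of $H_2(Z)$.

The product $L\times I$, the extended cores of the 2-handles, and the bands of the move form annuli $C\subset Q_H$ from $L$ to $L'$. The basis curves of each punctured torus bound the punctured tori of the next round of doubling. By downward induction, $X$ has depth $p$ and $Y$ has depth $n$ in $Z\setminus C$. ∎

Conant, Schneiderman and Teichner [CST2] convert Whitney towers into local moves when one of the two links is trivial. The next proof starts from their decomposition. A band sum with a mirror image then removes the restriction on the links.

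**Lemma 4.4.** *Condition (3) implies condition (2).*

*Proof.* If $h$ is not an integer, remove the double points of the top layer by finger moves across the boundaries of its disks. This creates only intersections with the layer just below. In either case, every unpaired point now lies between $\mathcal W_{p+2}$ and $\mathcal W_{n+2}$.

We use the following fact ([CST1, Lemma 2.18] and the proof of [CST2, Theorem 1]). After splitting a framed tower by finger moves, and doing Whitney moves on its clean disks, all double points of $\mathcal W_1$ lie in disjoint 4-balls, one for each unpaired point. Each ball meets $\mathcal W_1$ in disks. Their boundary is the Hopf link, Bing doubled according to the tree of the unpaired point. In our situation this link is an $h$-model.

Remove these balls, together with tubes joining them to $S^3\times\{0\}$ that miss the annuli. We obtain an embedded planar cobordism in $S^3\times I$ from a split union $L\sqcup H_1\sqcup\dots\sqcup H_r$ to $L'$, where the $H_i$ are $h$-models. Each component of the cobordism contains one component of $L$ and one of $L'$.

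Arrange that the minima come first, creating a split unlink $O$, and that all saddles occur at one later level. Choose a set $b$ of saddle bands forming a spanning tree in each component of the cobordism, and attach these first. They fuse $L\sqcup H_1\sqcup\dots\sqcup H_r\sqcup O$ into an $m$-component link $L_1$. The rest of the cobordism is planar, so it is a concordance from $L_1$ to $L'$.

Let $-H_i$ be the reversed mirror image of $H_i$. The usual symmetric band sum of $H_i$ with $-H_i$ is a slice link. Form this sum in a ball that misses $L$, $O$ and the other models. By shrinking and general position, we may put $-H_i$ in a small ball missing $b$, and keep the new bands disjoint from $b$.

Making these band sums on $L_1$ is a sequence of $h$-moves. The result is the fusion, along $b$, of $L$ with a split slice link. It is therefore concordant to $L$. ∎

To prove (1)⇒(3), we put surfaces into standard position without losing depth. Adding a *handle* to a surface means adding an oriented tube along an arc whose interior misses the surface. Homotopic arcs in a 4-manifold are isotopic, so the result depends, up to isotopy, only on the homotopy class of the arc in the exterior of the surface [Boy].

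**Lemma 4.5.** *Let $R\subset Q_P$ be a compact embedded surface, and let $\rho\colon\pi_1(Q_P\setminus R)\to\Gamma$ be a homomorphism. Let $G\subset Q_P\setminus R$ be a connected, properly embedded surface such that $\partial G=\mu_j$, the cycle $G-D_j$ is null-homologous in $Q_P$, and $\rho(\pi_1G)\subset\Gamma^{(d)}$.*

*Then there is a surface $G'\subset Q_P\setminus R$ with $\rho(\pi_1G')\subset\Gamma^{(d)}$ that is isotopic in $Q_P$, relative to the boundary, to $D_j$ with $g\ge1$ trivial handles.*

*Proof.* We first ignore $R$ and show that $G$ and $D_j$ become isotopic after adding handles to each. This is the stabilization theorem of Baykur and Sunukjian [BS]. We include the argument because our surfaces have boundary.

Let $D^+$ be a parallel copy of $D_j$, and let $A\subset\partial Q_P$ be the annulus between their boundaries. We have $G\cdot D^+=D_j\cdot D^+=0$. Adding handles to $G$ along arcs in $D^+$ therefore gives a surface $G_1$ disjoint from $D^+$.

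The closed surface $G_1\cup A\cup-D^+$ is null-homologous. Linking number with it defines a map from its complement to $S^1$, which may be taken constant on $\partial Q_P$ away from $A$. A regular level gives a connected embedded 3-manifold $V$ bounded by this surface and meeting $\partial Q_P$ only in $A$.

Give $V$ a handle decomposition from $G_1$ to $D^+$ with only 1-handles and 2-handles. Up to isotopy, the middle level is obtained from each of $G_1$ and $D^+$ by adding handles. Add one further trivial handle to both sides.

The complement of $D_j$ is simply connected, and it remains so when a trivial handle is added. Hence all the handles added to $D_j$ are trivial.

It remains to reposition the handles added to $G$, which we do one at a time. Suppose the current surface $F$ misses $R$ and satisfies $\rho(\pi_1F)\subset\Gamma^{(d)}$. Some class in $H_2(Q_P)$ has intersection number one with $F$, and $Q_P$ is simply connected. So $\pi_1(Q_P\setminus F)$ is perfect. It follows that
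$$\pi_1\big(Q_P\setminus(F\cup R)\big)^{(d)}\longrightarrow\pi_1(Q_P\setminus F)$$
is onto.

Close up the core of the next handle by a path on a push-off of $F$. By the surjectivity just shown, we can homotope the core in the exterior of $F$, fixing its ends, so that it misses $R$ and the closed-up loop lies in the group on the left. Add a thin handle along this new arc.

The result misses $R$ and is isotopic to the surface given by the original handle. Its fundamental group is generated by loops on $F$, the loop just chosen, and a belt circle that is null-homotopic in $Q_P\setminus R$. Hence $\rho$ maps it into $\Gamma^{(d)}$. Transport the remaining handles by the isotopy and continue. ∎

**Lemma 4.6.** *If $L\sim_hL'$, then $L$ and $L'$ cobound disjoint annuli in some $Q_P$. Here $P$ is obtained from a split union of Hopf links by $p+1$ rounds of doubling on one component of each Hopf link and $n+1$ rounds on the other.*

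*Proof.* Start with Proposition 3.4, and put $\Gamma=\pi_1(Z\setminus C)$. In this proof, depth is measured in $\Gamma$. We construct a decreasing sequence of submanifolds $Q_P\subset Z$, each containing $C$, by repeating the following step.

Suppose $\mu_j$ bounds an embedded connected surface $G\subset Q_P\setminus C$ of depth $e$, with $G-D_j$ null-homologous in $Q_P$. Apply Lemma 4.5, move $C$ by the resulting ambient isotopy, and remove a thin neighborhood of $G'$. The isotopy identifies the old and new groups $\Gamma$. By Lemma 3.3, this step doubles $P_j$, and the meridians of the new components have depth $e$.

*The first round.* Use the surfaces $G_j$ of Proposition 3.4. Treat those coming from the $X_i$ first, with $e=p$, and then those coming from the $Y_i$, with $e=n$. At each step, include the other untreated surfaces in $R$ and move them along with $C$.

When we reach $G_j$, the cycle $G_j-D_j$ is null-homologous in $Q_{P^0}$, but perhaps not in the current $Q_P$. By the Thom isomorphism, the kernel of $H_2(Q_P)\to H_2(Q_{P^0})$ is generated by tori $\gamma\times S^1$. Here $\gamma$ is a curve on a surface already removed and $S^1$ is the meridian of that surface.

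These tori lie in $M_P$ and miss the boundaries of the untreated surfaces. They have depth $e$, by our choice of order and because the meridian is trivial in $\Gamma$. Push copies of them to different levels of a thin collar, and use (T1) to correct the class of $G_j$. The step then applies.

*The later rounds.* Give a component *weight* $p$ if it came from some $X_i$, and weight $n$ if it came from some $Y_i$. We maintain two properties: the meridian of a component of weight $w$ has depth $w$, and any two weights differ by at most one.

Let $d$ be the largest weight. If $d\ge1$, choose a component $P_j$ of weight $d$. We will double it using a surface of depth $d-1$, and give the new components weight $d-1$. Put $\pi=\pi_1(Q_P\setminus C)$.

*Claim: $\mu_j\in\pi^{(d)}$.*

The map $\pi\to\Gamma$ is onto. Its kernel $\mathcal N$ is normally generated by the meridians of the removed surfaces. These are the longitudes of the components that have been doubled. They lie in $\partial B\setminus P$, and they have linking number zero with every component of $P$, because Bing patterns have winding number zero. If $\mathcal E\subset\pi$ is the image of the group of the link $P$, it follows that $\mathcal N$ lies in the normal closure of $[\mathcal E,\mathcal E]$.

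Every meridian of $P$ has depth $d-1$, so $\mathcal E\subset\pi^{(d-1)}\mathcal N$. Suppose $\mathcal N\subset\pi^{(r)}$ for some $r\le d-1$. Then $\mathcal E\subset\pi^{(r)}$, and therefore $\mathcal N\subset\pi^{(r+1)}$. Starting from $r=0$, we obtain $\mathcal N\subset\pi^{(d)}$. Since $\mu_j\in\pi^{(d)}\mathcal N$, the claim follows.

By the claim, $\mu_j$ bounds a properly immersed connected surface $G\subset Q_P\setminus C$ of depth $d-1$. The linking numbers of $P$ vanish, so each $P_i$ has a Seifert surface missing the other components. Cap it off to a closed connected surface $\Theta_i\subset M_P$.

The $\Theta_i$ form a basis of $H_2(Q_P)$. Each meets $\mu_i$ once and misses the other meridians. They have depth $d-1$, because $\pi_1(M_P)$ is normally generated by meridians. We use copies of them at successively lower levels of a thin collar of $M_P$.

Operation (T2) with $\Theta_j$ makes $G$ embedded. Then (T2) with $\Theta_j$, and (T1) with the other $\Theta_i$, make $G-D_j$ null-homologous. The depth is still $d-1$, so the step applies.

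After finitely many steps every weight is zero. The resulting link $P$ has the stated form. ∎

**Lemma 4.7.** *If $L$ and $L'$ cobound disjoint annuli $C\subset Q_P$, with $P$ as in Lemma 4.6, then they are Whitney tower concordant of height $h+2$.*

*Proof.* By transversality to the cocores, we may assume that $C$ meets the 2-handles in parallel copies of their cores. The boundaries of these copies form a link $P^\sharp\subset\partial B$ made of parallel copies of components of $P$. It suffices to show that $P^\sharp$ bounds a tower of height $h+2$ in $B$, since its first layer can then replace the cores.

Each Hopf link bounds two embedded disks meeting once. We follow the construction of $P^\sharp$ from these Hopf links, using two standard operations on towers (see [CST1, §3] for the first).

- When a component is Bing doubled, the two new components bound disks in a collar that meet in two points. The disk of the old component, extended across the collar, is a framed Whitney disk for these points.
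- When a component is copied, take a parallel copy of its disk and of every Whitney disk built on it. All these disks are embedded and framed, and no Whitney disk has both boundary arcs on disks being copied. So each copy has the same intersection pattern as its original.

If a component is omitted, delete its disk and the Whitney disks built on it.

At the end, the disks created in the last round form $\mathcal W_1$, those from the preceding round form $\mathcal W_2$, and so on. Copies of the two original disks of each Hopf link lie in $\mathcal W_{p+2}$ and $\mathcal W_{n+2}$. Their intersections are the only unpaired points. Every other intersection point lies within one layer and is paired by the next. This is a tower of height $h+2$. ∎

Lemmas 4.3, 4.4, 4.6 and 4.7, together with Proposition 3.2, prove Theorem 4.1.

## 5. Classification of Knots up to 1-Solve Equivalence

A knot is *algebraically slice* if its Seifert form vanishes on a summand of half rank.

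**Theorem 5.1.** *A knot is 1-solvable if and only if it is algebraically slice.*

A 1-solvable knot is 0.5-solvable, hence algebraically slice [COT]. For the converse, represent the half-rank summand by a link on the Seifert surface. As in [COT, DMOP], the difficulty comes from Martin's three invariants of this link. We regard them as a spin bordism class over a quotient of the Alexander module; Park and Powell [PP] treated the triple linking numbers in a related way. We show that this class dies when the module is suitably enlarged.

Let $\Lambda=\mathbb Z[t^{\pm1}]$. In this section, "torsion-free" and "rank" refer to the underlying abelian group unless we say otherwise. A *lattice* is a $\mathbb Z[s]$-module that is finitely generated and free over $\mathbb Z$. For a $\mathbb Z[s]$-module $N$, put
$$N_\Lambda=N[s^{-1},(1-s)^{-1}],$$
and make this a $\Lambda$-module by setting $t=1-s^{-1}$.

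If $N$ is a lattice, then $N_\Lambda$ is torsion-free, $t-1$ acts invertibly on it, and it has the square presentation matrix $1-(1-t)s$. In particular, $\operatorname{Ext}^2_\Lambda(N_\Lambda,\Lambda)=0$.

**Lemma 5.2.** *For every lattice $N$ there are lattices $N\subset N_1\subset N_2\subset\cdots$ such that each $N_i/N$ is a lattice and the following holds. If $\mathcal B_\infty=\bigcup_i(N_i)_\Lambda$, then $t-1$ is surjective on $\mathcal B_\infty^{\otimes k}$ for $k=1,2,3$. Here tensor products are over $\mathbb Z$ and $t$ acts diagonally.*

*Proof.* For monic $f\in\mathbb Z[s]$, let $E_f=\operatorname{Hom}_{\mathbb Z}(\mathbb Z[s]/(f),\mathbb Z)$. Let $E$ be the union of these lattices inside $\operatorname{Hom}_{\mathbb Z}(\mathbb Z[s],\mathbb Z)$.

Choose a basis $\phi_1,\dots,\phi_r$ of $\operatorname{Hom}_{\mathbb Z}(N,\mathbb Z)$. The map $x\mapsto(g\mapsto\phi_j(gx))_j$ embeds $N$ in $E^r$ as a $\mathbb Z[s]$-module. Evaluation at $g=1$ splits this embedding over $\mathbb Z$. Take $N_i=E_{f_i}^r$, where $f_1$ annihilates $N$ and the $f_i$ form a cofinal sequence of monic polynomials under divisibility. Then $\mathcal B_\infty=(E^r)_\Lambda$.

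Let $s_j$ denote the action of $s$ on the $j$th tensor factor. On $\mathcal B_\infty^{\otimes k}$, the operator $t-1$ is a unit times
$$\delta=s_1\cdots s_k-(s_1-1)\cdots(s_k-1).$$
So it suffices to show that $\delta$ is surjective on $E^{\otimes k}$.

Put $R=\mathbb Z[s_1,\dots,s_k]$. Call an ideal *cofinite* if its quotient is finitely generated over $\mathbb Z$, or equivalently if it contains a monic polynomial in each $s_j$. Then $E^{\otimes k}$ is the module of additive maps $R\to\mathbb Z$ that vanish on a cofinite ideal.

For $k=1$ we have $\delta=1$. For $k=2$ we have $\delta=s_1+s_2-1$, and we put $R_0=\mathbb Z[s_1]$. For $k=3$, put
$$u=s_1+s_3-1,\qquad v=s_2+s_3-1,\qquad R_0=\mathbb Z[u,v].$$
Expanding gives
$$\delta=uv-s_3(s_3-1).$$
In both cases $R=R_0[s_k]$, and $\pm\delta$ is monic in $s_k$. Taking the quotient in division by $\delta$ thus defines an $R_0$-linear map $q\colon R\to R$ with $q(\delta g)=g$.

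Let $\phi\in E^{\otimes k}$ vanish on the cofinite ideal $\mathfrak a$, and put $\psi=\phi\circ q$. Then $\delta\psi=\phi$. Moreover, $\psi$ vanishes on the ideal
$$\delta\mathfrak a+(\mathfrak a\cap R_0)R.$$
This ideal is cofinite: $R_0/(\mathfrak a\cap R_0)$ is finitely generated over $\mathbb Z$, and $\delta\mathfrak a$ contains a polynomial monic in $s_k$ over $R_0$. Hence $\psi\in E^{\otimes k}$. ∎

Now let $K$ be algebraically slice. Put $M=M_K$ and $\mathcal A=H_1(M;\Lambda)$.

**Lemma 5.3.** *The manifold $M$ bounds a compact spin 4-manifold $W$ of signature zero, with $H_1(M)\to H_1(W)$ an isomorphism, that has the following property. Let $\mathcal B=H_1(W;\Lambda)$, and let $\mathcal B_0\subset\mathcal B$ be the image of $\mathcal A$. Then $\mathcal B_0$, $\mathcal B$ and $\mathcal B/\mathcal B_0$ are each of the form $N_\Lambda$ for a lattice $N$, and $\operatorname{rank}\mathcal B_0=\frac12\operatorname{rank}\mathcal A$.*

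*Proof.* Choose a Seifert surface $\Sigma$ with a geometric symplectic basis $J_1,\dots,J_g,J_1^*,\dots,J_g^*$ in which the Seifert matrix is
$$V=\begin{pmatrix}0&A+1\\A^T&*\end{pmatrix}.$$
The matrix $tV-V^T$ presents $\mathcal A$ on the linking duals of these curves. Let $\mathcal P$ be the submodule generated by the duals of the $J_i^*$. It contains the lifts of the $J_i$.

The quotient $\mathcal B_0=\mathcal A/\mathcal P$ is presented by $1+(1-t)A^T$, so it equals $N_\Lambda$ for a lattice $N$. If $f$ is the determinant of this matrix, the Alexander polynomial is $f(t)f(t^{-1})$ up to a unit. Hence $\mathcal B_0$ and $\mathcal P$ each have half the rank of $\mathcal A$.

Give $M$ the spin structure that extends over the trace of the 0-surgery, and consider the homomorphism $\pi_1(M)\to\mathcal B_0\rtimes\mathbb Z$. Attach 0-framed 2-handles to $M\times I$ along the $J_i$. They compress the capped-off surface $\Sigma$ to a sphere, along which we attach a 3-handle. Both the spin structure and the homomorphism extend over this cobordism.

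Call the other end $M'$. The map to $\mathbb Z$ counts intersections with the sphere, so $\pi_1(M')$ maps into $\mathcal B_0$. Thus $M'$ defines a class in $\Omega_3^{\rm spin}(\mathcal B_0)$.

For any torsion-free abelian group $\mathcal G$, the Atiyah–Hirzebruch spectral sequence gives a natural filtration of $\Omega_3^{\rm spin}(\mathcal G)$ with quotients
$$\mathcal G\otimes\mathbb Z_2,\qquad \textstyle\bigwedge^2\mathcal G\otimes\mathbb Z_2,\qquad\bigwedge^3\mathcal G.$$
Indeed, the sequence collapses for tori, which split stably as wedges of spheres, and the general case is a direct limit. By Lemma 5.2, $t-1$ is surjective on each of these quotients when $\mathcal G=\mathcal B_\infty$. It is therefore surjective on $\Omega_3^{\rm spin}(\mathcal B_\infty)$.

Bordism commutes with direct limits, so $[M']\in(t-1)\Omega_3^{\rm spin}(\mathcal B)$ for some $\mathcal B=(N_i)_\Lambda$. Inner automorphisms act trivially on bordism. Hence
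$$[M]=[M']=0\in\Omega_3^{\rm spin}(\mathcal B\rtimes\mathbb Z).$$

Let $W$ be a connected null-bordism. The group $\mathcal B\rtimes\mathbb Z$ is finitely generated, so after adding copies of $S^1\times S^3$ we may assume that $\pi_1(W)$ maps onto it. The kernel of $H_1(W;\Lambda)\to\mathcal B$ is finitely generated over $\Lambda$. Its generators are represented by loops that are trivial in $\mathcal B\rtimes\mathbb Z$, and we kill them by spin surgery. Now $H_1(W;\Lambda)=\mathcal B$. Since $t-1$ is invertible on $\mathcal B$, the group $H_1(W)$ is infinite cyclic and is generated by the meridian.

Gluing $W$ to the trace of the 0-surgery gives a closed spin manifold with the same signature as $W$. By Rochlin's theorem this signature is divisible by 16. We make it zero by adding K3 surfaces with the appropriate orientation. ∎

**Lemma 5.4.** *Let $\mathcal H=H_2(W;\Lambda)$. The quotient of $\mathcal H$ by its $\Lambda$-torsion is a free $\Lambda$-module, and the intersection form $\lambda$ on this quotient is nonsingular.*

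*Proof.* Write $e^i(-)=\operatorname{Ext}^i_\Lambda(-,\Lambda)$. Since $e^2(\mathcal B)=0$ and $e^i(\mathbb Z)=0$ for $i\geq2$, the universal coefficient spectral sequence gives
$$0\to e^1(\mathcal B)\to H^2(W;\Lambda)\to\operatorname{Hom}_\Lambda(\mathcal H,\Lambda)\to0 .$$
It also gives $H^2(M;\Lambda)=e^1(\mathcal A)$.

Poincaré duality identifies the restriction $\varrho\colon H^2(W;\Lambda)\to H^2(M;\Lambda)$ with the boundary map $H_2(W,M;\Lambda)\to\mathcal A$. So $\ker\varrho$ is the image of $\mathcal H$, and $\operatorname{im}\varrho$ has the rank of $\mathcal P$.

On $e^1(\mathcal B)$, the map $\varrho$ is the composite
$$e^1(\mathcal B)\to e^1(\mathcal B_0)\to e^1(\mathcal A).$$
The first map is onto, because $e^2(\mathcal B/\mathcal B_0)=0$. The second is injective, and its cokernel embeds in
$$e^1(\mathcal P)=\operatorname{Hom}_\Lambda(\mathcal P,\Lambda/\Delta_K).$$
This group is torsion-free, because the Alexander polynomial $\Delta_K$ is primitive.

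Thus $\varrho(e^1(\mathcal B))$ is a subgroup of $\operatorname{im}\varrho$ with torsion-free quotient. Its rank is $\operatorname{rank}\mathcal B_0=\operatorname{rank}\mathcal P$, so it is all of $\operatorname{im}\varrho$. It follows that
$$H^2(W;\Lambda)=e^1(\mathcal B)+\ker\varrho .$$

Hence the adjoint $\mathcal H\to\operatorname{Hom}_\Lambda(\mathcal H,\Lambda)$ of $\lambda$ is onto. Comparing $\Lambda$-ranks shows that its kernel is the $\Lambda$-torsion of $\mathcal H$. Finally, the dual of a finitely generated $\Lambda$-module is projective, since $\Lambda$ has global dimension two, and finitely generated projective $\Lambda$-modules are free. ∎

*Proof of Theorem 5.1.* Take $W$ as above. Its infinite cyclic cover is spin, so $\lambda(x,x)$ has even constant term for every $x$. Hence $\lambda$ has a quadratic refinement.

By Shaneson's theorem [Sha], the Witt group $L_4(\Lambda)$ of nonsingular quadratic forms on free $\Lambda$-modules is infinite cyclic and is detected by the ordinary signature. So after adding copies of $S^2\times S^2$ to $W$, the form of Lemma 5.4 has a hyperbolic basis. Lift this basis to classes $x_i,y_i\in\mathcal H$.

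The Wang sequence gives $H_2(W)=\mathcal H/(t-1)\mathcal H$. The ordinary intersection form on $H_2(W)$ is unimodular, because $H_1(M)\cong H_1(W)\cong\mathbb Z$. The $\Lambda$-torsion of $\mathcal H$ maps into its radical, and therefore to zero. Hence the $x_i,y_i$ project to a basis of $H_2(W)$.

Represent these classes by closed connected surfaces in the cover, and project them to generically immersed surfaces in $W$. These have depth 1. Their normal Euler numbers are even, and we make them zero by adding local kinks.

Since the basis is hyperbolic, all double points, except one positive point for each pair $x_i,y_i$, can be matched in pairs of opposite sign whose Whitney circles lift to the cover. Remove each pair by tubing one sheet along the Whitney arc in the other. This adds a null-homotopic loop and a copy of the Whitney circle to the surface, so it preserves depth 1. It also preserves the class in $H_2(W)$. We obtain a 1-system representing a basis of $H_2(W)$. ∎

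## 6. Applications of the Main Theorem

We first remove the hypothesis on linking numbers from Martin's theorem. Condition (3) below is that of Meilhan and Yasuhara. Present $L$ and $L'$ as closures of bottom tangles, with integer Milnor invariants $\mu$ and $\mu'$ respectively.

**Corollary 6.1.** *For any $m$-component links $L$ and $L'$, the following conditions are equivalent:*

1. *$L\sim_0L'$;*
2. *$L$ and $L'$ are band-pass equivalent;*
3. *the links have the same linking numbers, corresponding components have the same Arf invariant, and there are integers $x_{ij}$ such that*
$$\mu'(jiij)-\mu(jiij)\equiv\mu(ij)(x_{ij}+x_{ji})\pmod 2$$
*for all $i<j$, and*
$$\mu'(ijk)-\mu(ijk)=\mu(ij)(x_{ki}-x_{kj})+\mu(jk)(x_{ij}-x_{ik})+\mu(ki)(x_{jk}-x_{ji})$$
*for all $i<j<k$.*

*Proof.* The equivalence of (2) and (3) is [MY, Theorem 2(1)].

For (2)⇒(1) we follow [Mar]. A band-pass move is 0-surgery on a Hopf link whose components encircle the two bands. The trace is $(S^3\times I)\#(S^2\times S^2)$, and it contains the annuli $L\times I$. Each of its two standard spheres meets the annuli in two points of opposite sign on a single annulus. Tubing along disjoint arcs in the annuli turns the spheres into a 0-system.

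For (1)⇒(2), apply Theorem 4.1. Concordant links are band-pass equivalent by a theorem of Shibuya; see [MY, §1]. A 0-model becomes an unlink after one band-pass move, which can be made away from the bands of a 0-move. So, up to a band-pass move, a 0-move is a fusion with a split unlink, and this preserves the concordance class. ∎

**Corollary 6.2.** *For knots $K$ and $K'$, the following conditions are equivalent:*

1. *$K\sim_1K'$;*
2. *$K$ and $K'$ are related by concordances and 1-moves;*
3. *$K$ and $K'$ are Whitney tower concordant of height 3;*
4. *$K$ and $K'$ are algebraically concordant.*

*In particular, $\mathcal C^1/\mathcal F^1_1\cong\mathbb Z^\infty\oplus\mathbb Z_2^\infty\oplus\mathbb Z_4^\infty$.*

*Proof.* Theorem 4.1 gives the equivalence of the first three conditions. Condition (2) is preserved by connected sum with a fixed knot, so it holds exactly when $K\#-K'$ is 1-solvable. Now apply Theorem 5.1. The last statement is Levine's computation of the algebraic concordance group [Lev]. ∎

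Finally, Theorem 5.1 is special to knots.

**Proposition 6.3.** *For every $m\ge2$ there is an $m$-component link that is 0.5-solvable but not 1-solvable.*

*Proof.* Let $F$ be the free group of $U$, let $x,y$ be two of its meridional generators, and put $c=[x,y]$. Choose an unknotted genus three handlebody $V\subset S^3\setminus U$ whose standard based loops represent
$$\eta_1=c,\qquad\eta_2=xcx^{-1},\qquad\eta_3=ycy^{-1}.$$
This is possible because crossing changes of a spine do not affect these classes.

View $V$ as the exterior of a trivial string link with meridians $\eta_i$, and replace it by the exterior of the Borromean string link. This infection [CFT] turns $U$ into a link $L\subset S^3$. The 0-surgery on the Borromean rings is $T^3$, and it is the union of the Borromean string link exterior and a copy of $V$. Gluing along $V$ gives
$$W_0=\natural^m(S^1\times B^3)\cup_V(T^3\times I),$$
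a cobordism between $M_L$ and $T^3$. The $\eta_i$ form a basis of $\pi_1(T^3)$.

Cap off $T^3$ with $T^2\times D^2$ so that $\partial D^2=\eta_3$. First homology is then free on the meridians of $L$. Second homology has a basis consisting of $X=T^2\times\{0\}$ and a surface $Y$, the union of a fiber $D^2$ with a pushed-in Seifert surface for $\eta_3$ in $S^3\setminus U$. Both parts of $Y$ induce the 0-framing on $\eta_3$. The surfaces $X$ and $Y$ meet once, and $X$ has depth 1. So $L$ is 0.5-solvable.

Choose characters $\chi_1,\chi_2\colon F\to\mathbb C^\times$ whose $2m$ values on the generators are algebraically independent, and put $\chi_3=(\chi_1\chi_2)^{-1}$. Let $u_a\colon F\to\mathbb C_{\chi_a}$ be the crossed homomorphism taking $x$ to 1 and the other generators to 0. Then $u_a(c)\ne0$. Since $u_a$ kills $F^{(2)}$, it defines a class in $H^1(W_0;\mathbb C_{\chi_a})$. Evaluating the cup product on the two ends of $W_0$ gives
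$$\langle u_1u_2u_3,[M_L]\rangle=\pm\det\big(u_a(\eta_b)\big)=\pm\Big(\prod_au_a(c)\Big)\det\big(1,\ \chi_a(x),\ \chi_a(y)\big)_{a=1,2,3}\ne0 .$$

Suppose that $L$ is 1-solvable, with $W$ as in Definition 2.1 and $b_2(W)=2k$. Take coefficients in the fraction field $\mathcal K$ of $\mathbb Z[\mathbb Z^m]$. By [COT, Propositions 2.10 and 2.11],
$$H_1(W,M_L;\mathcal K)=0,\qquad\dim H_1(M_L;\mathcal K)\le m-1.$$
By duality, $H_3(W;\mathcal K)=0$. The 1-system lifts to the $\mathbb Z^m$-cover, so $\dim H_2(W;\mathcal K)\ge2k$. The Euler characteristic of $W$ is $1-m+2k$, which forces $\dim H_1(W;\mathcal K)\ge m-1$.

Hence $H_1(M_L;\mathcal K)\to H_1(W;\mathcal K)$ is an isomorphism. Each $\chi_a$ embeds $\mathcal K$ in $\mathbb C$, so each $u_a|_{M_L}$ extends over $W$. Their product then vanishes on $[M_L]$, a contradiction. ∎
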